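\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cV}{\mathcal V}
\newcommand{\cG}{\mathcal G}
\newcommand{\cE}{\mathcal E}
\newcommand{\cR}{\mathcal R}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fd}{\mathfrak d}
\newcommand{\Hb}{H_{\rm bulk}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\title[Singular continuous surface spectrum]{Singular continuous surface spectrum for crystals terminated along a generic plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

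\begin{abstract}
We consider a periodic Schr\"odinger operator in dimension two or three, terminated along a line or plane by a Dirichlet wall or by the vacuum. An irrational cut fills the spectral gaps of the bulk with surface spectrum. We determine the type of this spectrum for generic data. For a generic analytic potential there is a dense $G_\delta$ set of orientations for which it is purely singular continuous, in every gap and for every position of the cut. The spectral measures have Hausdorff dimension zero and packing dimension one. For the same potentials, the surface spectrum of every rational cut is purely absolutely continuous. No coupling constant is assumed to be large or small.
\end{abstract}

\maketitle

\section{Introduction}

An electron whose energy lies in a spectral gap of a crystal cannot travel through the bulk, but it may be bound to a surface. If the surface is parallel to a lattice plane, Floquet--Bloch theory applies along it and organizes the surface states into bands \cite{DS}.

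Most orientations are not of this kind. An irrational surface passes through the unit cells at a dense set of heights, so that a perfectly periodic bulk acquires a quasi-periodic boundary. Gontier \cite{Go} proved that for an irrational Dirichlet half-plane every bulk gap is completely filled with spectrum. This raises the question of whether that spectrum is pure point, absolutely continuous or singular continuous. The answer governs the long-time behavior of a wave packet on the surface. As Amenoagbadji and Weinstein \cite{AW} have recently pointed out, the gap-filling theorems give no information about it.

{\it We answer this question for generic potentials and Baire-generic orientations, in dimensions two and three: the spectrum that fills the gaps is purely singular continuous.}

\subsection{Mathematical setup}

Let $d\in\{2,3\}$ and fix $\varrho>0$. Let $\cV$ be the separable Banach space of real $\Z^d$-periodic functions with
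\[
\|V\|_{\cV}=\sum_{m\in\Z^d}|\widehat V(m)|\,e^{\varrho|m|}<\infty .
\]
The {\it bulk Hamiltonian} is $\Hb=-\Delta+V$ on $L^2(\R^d)$. For a unit vector $n$ and $t\in\R$, the {\it surface Hamiltonian} $H_{n,t}$ is one of the following operators.
\begin{itemize}
\item[(D)] {\it Dirichlet wall:} $-\Delta+V$ on $L^2(\{x\cdot n>t\})$, with Dirichlet boundary condition.
\item[(F)] {\it Free surface:} $-\Delta+V\,{\bf 1}_{\{x\cdot n>t\}}$ on $L^2(\R^d)$. In this case we always assume $\max V<0$.
\end{itemize}
We treat both cases together. The set of {\it gap energies} is
\[
\cG=\{E>\inf\sigma(\Hb):\ E\notin\sigma(\Hb)\},
\]
with the further restriction $E<0$ in case (F). It is non-empty for an open set of potentials, which contains $\lambda(\sum_i\cos2\pi x_i-d-1)$ for large $\lambda$. We call $n$ {\it rational} if it is parallel to a vector of $\Z^d$.

\begin{definition}\label{def:negl}
A closed set $C\subset\cV$ is {\it thin} if, for some $l$, it meets every translate of the space of real trigonometric polynomials of degree $\le l$ in a set of Lebesgue measure zero. A subset of $\cV$ is {\it negligible} if it is covered by countably many thin sets.
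\end{definition}

Thin sets are nowhere dense, so the complement of a negligible set contains a dense $G_\delta$. By Fubini's theorem, a negligible set also has probability zero for any random element of $\cV$ whose sine and cosine coefficients are independent and have densities.

\subsection{Main results}

\begin{theorem}[Generic surfaces]\label{thm:main}
For every $V$ outside a negligible set there is a dense $G_\delta$ set $\mathcal D\subset S^{d-1}$ such that the following hold for all $n\in\mathcal D$ and all $t\in\R$.
\begin{enumerate}
\item $\cG\subset\sigma(H_{n,t})$, and the spectrum of $H_{n,t}$ in $\cG$ is purely singular continuous.
\item There is a Borel set $B\subset\cG$ of Hausdorff dimension zero such that ${\bf 1}_{\cG\setminus B}(H_{n,t})=0$.
\item ${\bf 1}_{B'}(H_{n,t})=0$ for every Borel set $B'\subset\cG$ of packing dimension less than one.
\end{enumerate}
\end{theorem}

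\begin{theorem}[Rational surfaces]\label{thm:rat}
For every $V$ outside a negligible set, every rational $n$ and every $t$, the spectrum of $H_{n,t}$ in $\cG$ is purely absolutely continuous. In particular, no surface band in $\cG$ is flat.
\end{theorem}

\begin{remark}[Mechanism]
Tilt a rational surface by a small angle $\varepsilon$. The height of the cut within the unit cell then changes slowly along the surface. The energy of a surface state increases strictly with this height, so the tilt acts like a weak electric field. It breaks each surface band into Wannier--Stark levels, which are sharp to all orders in $\varepsilon$. A generic orientation is approximated extremely well both by rational surfaces and by such tilted ones.
\end{remark}

\begin{remark}[Scope]
The set $\mathcal D$ is large in the sense of Baire; we make no claim about its measure. The spectral type at Diophantine orientations and for the exceptional potentials is not determined here. The assumption $d\le3$ is needed for the count of band crossings in Section \ref{sec:count}.
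\end{remark}

\subsection{Relation to previous work}

Scattering theory for a half-crystal with a periodic surface goes back to Davies and Simon \cite{DS}. Flat bands are excluded for periodic line defects in planar media in \cite{HR}. They do occur at rational edges of the honeycomb tight-binding model \cite{FFW}.

Besides \cite{Go}, gap filling is studied for small-angle grain boundaries in \cite{HK} and for soft walls in \cite{GGV}. The problem of the spectral type at a general angle is raised in \cite{HK} for grain boundaries. A non-zero Chern number forces absolutely continuous edge spectrum \cite{BW,BY}, but Chern numbers vanish for the real operators considered here. The closest results on spectral type known to us concern lattice models with a prescribed quasi-periodic potential: the Maryland model \cite{FP,Si85}, its surface version \cite{KP}, and general monotone potentials \cite{JK}. We know of no earlier example of singular continuous spectrum produced by one flat cut through a periodic Schr\"odinger operator.

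Several ideas in the proof are borrowed. The category argument follows Simon's Wonderland theorem \cite{Si95} and its refinement to fractal dimensions \cite{CO}. Reduction of a slowly varying periodic problem to a scalar one is the method of effective Hamiltonians \cite{GMS}. Fedotov and Klopp \cite{FK} related the spectral type of one-dimensional adiabatic problems to the shape of their iso-energy curves. Transversality as a route to simple eigenvalues is due to Uhlenbeck \cite{Uh}. The new steps are the concentration estimate of Proposition \ref{prop:tilt} and the independence of products of surface states proved in Lemmas \ref{lem:quad} and \ref{lem:per}.

\subsection{Outline of the paper}

Section \ref{sec:rat} describes rational surfaces. Section \ref{sec:key} states the two propositions on which the theorems rest, and Section \ref{sec:proof} deduces the theorems from them. The propositions are proved in Sections \ref{sec:tilt} and \ref{sec:gen}. Appendix \ref{app:fill} proves gap filling in the generality we need.

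\subsection{Notation}

\begin{enumerate}
\item $\nu=d-1$, $D_y=-i\nabla_y$ and $D_s=-i\partial_s$.
\item Inner products are linear in the second argument. The functional $\langle e,\cdot\rangle$ is written $e^*$.
\item For $\varphi\in C_c^\infty(\R^d)$, $\mu_{n,t}$ is the spectral measure of $H_{n,t}$ for the vector $\varphi$. In case (D), $\varphi$ is first restricted to the half-space.
\end{enumerate}

\section{Rational surfaces}\label{sec:rat}

\subsection{The surface state eigenvalue problem}

Fix $n_0=m/|m|$ with $m\in\Z^d\setminus\{0\}$. Write $x=y+sn_0$ with $y\in n_0^\perp\cong\R^\nu$. The lattice $\Gamma=\Z^d\cap n_0^\perp$ has rank $\nu$. Let $\Gamma^*=\{b:b\cdot\Gamma\subset2\pi\Z\}$, and give $\T=\R^\nu/\Gamma^*$ its normalized measure.

Let $\fh$ be $L^2$ of the half-cylinder $(\R^\nu/\Gamma)\times(0,\infty)$ in case (D), and of the full cylinder in case (F). Let $\fd$ be $H^2\cap H^1_0$ of the same set. On the domain $\fd$ define
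\[
h(k,\tau)=(D_y+k)^2+D_s^2+{\bf 1}_{\{s>0\}}V(y,s+\tau).
\]
For $b\in\Gamma^*$,
\begin{equation}\label{eq:sym}
\begin{gathered}
h(k+b,\tau)=e^{-ib\cdot y}h(k,\tau)e^{ib\cdot y},\\
h(k,\tau+|m|)=h(k,\tau),\qquad \overline{h(k,\tau)}=h(-k,\tau).
\end{gathered}
\end{equation}
The Floquet--Bloch transform
\[
\widetilde\psi(k)(y,s)=\sum_{\gamma\in\Gamma}e^{-ik\cdot(y+\gamma)}\psi(y+\gamma,s)
\]
is unitary onto the $\fh$-valued $L^2$ functions satisfying $\widetilde\psi(k+b)=e^{-ib\cdot y}\widetilde\psi(k)$. After a translation in $s$, it turns $H_{n_0,t}$ into $\int_\T^\oplus h(k,t)\,dk$.

The bulk operator on the full cylinder has its spectrum in $\sigma(\Hb)$. A singular Weyl sequence for $h(k,\tau)$ escapes to $|s|=\infty$, where it sees either the bulk or the vacuum. Hence the spectrum of $h(k,\tau)$ in $\cG$ is discrete.

If $h(k,\tau)e=Ee$ with $E\in\cG$ and $e\ne0$, we call $u=e^{ik\cdot y}e(y,s-\tau)$ a {\it surface state}. It solves $(-\Delta+V)u=Eu$ in $\{s>\tau\}$ and does not vanish identically there. In case (F) the last assertion holds because the Dirichlet Laplacian on the vacuum side has no negative eigenvalue.

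\subsection{Schur complement reduction}\label{sec:schur}

We use the standard Lyapunov--Schmidt reduction; see \cite{FW} for its use in an edge problem on a cylinder. Fix a point $z_0=(V,k,\tau,E)$ with $E\in\cG$, and let $e_1,\dots,e_r$ be an orthonormal basis of $\ker(h-E)$ at $z_0$. Let $P$ be the projection onto this kernel and $P^\perp=1-P$. For $z$ near $z_0$ set
\[
S(z)=P(h-E)P-PhP^\perp\big[P^\perp(h-E)P^\perp\big]^{-1}P^\perp hP .
\]
This Hermitian $r\times r$ matrix is smooth in $z$ and real-analytic in $k$, and $\dim\ker S(z)=\dim\ker(h-E)$. In particular, $S$ vanishes at every nearby point where the multiplicity is again $r$. Since $P^\perp hP=0$ at $z_0$, the derivative of $S$ at $z_0$ in a direction $W\in\cV$ is
\begin{equation}\label{eq:dS}
\partial_VS_{ij}[W]=\int_{(\R^\nu/\Gamma)\times(\tau,\infty)}W\,\overline{u_i}\,u_j ,
\end{equation}
where $u_i$ is the surface state associated with $e_i$.

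\subsection{Iso-energy sheets}

Let $\cE=\cE(V,n_0)$ be the set of $E\in\cG$ that are multiple eigenvalues of $h(k,\tau)$ for some $(k,\tau)$. By \eqref{eq:sym} and compactness, $\cE$ is relatively closed in $\cG$.

\begin{lemma}\label{lem:sheets}
Let $I\subset\cG\setminus\cE$ be a compact interval. The set of $(k,\tau,E)$ with $E\in I\cap\sigma(h(k,\tau))$ is a disjoint union of smooth graphs $\tau=T_j(k,E)$, finitely many per period in $\tau$. Moreover:
\begin{enumerate}
\item The simple eigenvalue $\lambda(k,\tau)$ that equals $E$ on such a graph satisfies $\partial_\tau\lambda>0$ there. Hence $\partial_ET_j>0$.
\item Each $T_j$ is $\Gamma^*$-periodic in $k$.
\item There are smooth normalized eigenvectors $e_j(k,E)\in\fd$ of $h(k,T_j(k,E))$, with eigenvalue $E$, such that $e_j(k+b,E)=e^{-ib\cdot y}e_j(k,E)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a normalized eigenvector $e$ we have $\partial_\tau\lambda=\int_{s>0}(\partial_sV)|e|^2$. Multiply the eigenvalue equation by $\partial_s\overline e$, integrate, and take the real part. This gives
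\[
\partial_\tau\lambda=\int_{s=0}|\partial_se|^2\quad\text{in case (D)},\qquad
\partial_\tau\lambda=-\int_{s=0}V|e|^2\quad\text{in case (F)}.
\]
Suppose this is zero. In case (D) the Cauchy data of $e$ vanish, and we extend $e$ by zero. In case (F), $e$ vanishes at $s=0$, and hence for $s<0$ because $E<0$. Either way we obtain an eigenfunction of the bulk operator on the full cylinder, which contradicts $E\in\cG$. This proves (1).

By (1) and periodicity in $\tau$, the set in question is a covering space of $\R^\nu\times I$. It is therefore a union of graphs, which we label in increasing order. The reflection $k\mapsto-k$ permutes the graphs and fixes $k=0$, so each $T_j$ is even in $k$. For $b\in\Gamma^*$ we have $T_j(k+b,E)=T_{j'}(k,E)$ for some $j'$. Taking $k=-b/2$ and using evenness gives $j'=j$. This proves (2).

The eigenlines along a graph now form a complex line bundle over $\T\times I$, and (3) says that it is trivial. For $\nu=1$ this is automatic. For $\nu=2$ we use the usual time-reversal argument (compare \cite{Ne}). The map $k\mapsto-k$ preserves orientation and, by \eqref{eq:sym}, pulls the bundle back to its conjugate. The Chern number thus equals its own negative and vanishes.
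\end{proof}

\section{Non-degeneracy and concentration}\label{sec:key}

\begin{proposition}[Generic non-degeneracy]\label{prop:gen}
For every $V$ outside a negligible set and every rational $n_0$:
\begin{enumerate}
\item The set $\cE(V,n_0)$ is countable.
\item There is no $(\tau,E)\in\R\times\cG$ such that $E\in\sigma(h(k,\tau))$ for all $k$.
\end{enumerate}
\end{proposition}

Given $n_0$, fix a unit vector $\omega\in n_0^\perp$ and $c>0$ with
\begin{equation}\label{eq:dio}
|\omega\cdot\gamma|\ge c|\gamma|^{-2},\qquad\gamma\in\Gamma\setminus\{0\}.
\end{equation}
For $\nu=1$ either unit vector will do, and for $\nu=2$ almost every one. The {\it tilted normals} are
\[
n_\varepsilon=\frac{n_0-\varepsilon\omega}{\sqrt{1+\varepsilon^2}} .
\]

\begin{proposition}[Concentration on a tilted surface]\label{prop:tilt}
Fix $V$, a rational $n_0$, a compact interval $I\subset\cG\setminus\cE$, a function $\varphi\in C_c^\infty(\R^d)$ and integers $K,N\ge1$. There is a constant $C$ with the following property. For all small $\varepsilon>0$ and all $|t|\le K$, there is a union $\cR$ of at most $C\varepsilon^{-4}$ intervals of length $\varepsilon^N$ such that
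\[
\mu_{n_\varepsilon,t}(I\setminus\cR)\le C\varepsilon^{2N}.
\]
\end{proposition}

The number of intervals grows at a rate that does not depend on $N$. This is what will produce Hausdorff dimension zero.

\section{Spectral type; proofs of Theorems \ref{thm:main} and \ref{thm:rat}}\label{sec:proof}

Throughout this section $V$ satisfies the conclusions of Proposition \ref{prop:gen}.

\subsection{Proof of Theorem \ref{thm:rat}}

Fix $n_0$, $t$ and $E\in\cG$. The set $\{k:E\in\sigma(h(k,t))\}$ is locally the zero set of a real-analytic function, namely $\det S$. By Proposition \ref{prop:gen}(2) it is not all of $\R^\nu$, so it has measure zero. Thus $H_{n_0,t}$ has no eigenvalue in $\cG$, and the countable set $\cE$ has zero spectral projection.

In $\cG\setminus\cE$ the eigenvalues of $h(k,t)$ are given by countably many real-analytic functions on balls in $k$. None of them is constant, so their gradients are non-zero almost everywhere. The preimage of a Lebesgue null set under each is therefore null. Hence null subsets of $\cG$ have zero spectral projection. \qed

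\subsection{Proof of Theorem \ref{thm:main}}

After a rigid motion, $H_{n,t}$ acts on a fixed domain. Its potential is uniformly bounded and depends continuously on the motion, locally uniformly in $x$. The resolvent is therefore strongly continuous, and $\int f\,d\mu_{n,t}$ is continuous in $(n,t)$ for each $f\in C_c(\R)$.

Fix $\varphi$, a function $f\in C_c(\cG)$ with $0\le f\le1$, numbers $\alpha,\delta\in(0,1)$ and an integer $K$. With $\mu=\mu_{n,t}$, set
\[
M_r(E)=\int\Big(1-\frac{|E-E'|}r\Big)_+d\mu(E').
\]
Then
\begin{equation}\label{eq:M}
\tfrac12\mu([E-r/2,E+r/2])\le M_r(E)\le\mu([E-r,E+r]).
\end{equation}
Define
\[
A_r(n,t)=\int f\min\{1,r^{\alpha-1}M_r\}\,d\mu,\qquad
B_r(n,t)=\int f\,(1-r^{-\alpha}M_r)_+\,d\mu .
\]
For fixed $r$ the functions $M_r$ are uniformly Lipschitz in $E$, so $A_r$ and $B_r$ are continuous in $(n,t)$.

Let $\mathcal U_A$ be the set of $n$ such that for every $|t|\le K$ there is an $r\in(0,\delta)$ with $A_r(n,t)<\delta$. Define $\mathcal U_B$ in the same way. Both sets are open, because $[-K,K]$ is compact.

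\medskip\noindent{\it Density of $\mathcal U_A$.}
If $n$ is rational, Theorem \ref{thm:rat} gives $M_r(E)=O(r)$ for $\mu$-almost every $E\in\cG$. By dominated convergence $A_r\to0$ as $r\to0$. So $\mathcal U_A$ contains every rational $n$.

\medskip\noindent{\it Density of $\mathcal U_B$.}
Fix a rational $n_0$. We show that $n_\varepsilon\in\mathcal U_B$ for all small $\varepsilon>0$.

The set $\cE\cap\supp f$ is compact and countable. Choose continuous functions $0\le\theta_i\le1$ that equal $1$ near this set and decrease to its indicator function. By Theorem \ref{thm:rat} and Dini's theorem, $\int f\theta_i\,d\mu_{n_0,t}\to0$ uniformly for $|t|\le K$. By continuity in $(n,t)$ we can fix $i$ so that
\[
\int f\theta_i\,d\mu_{n_\varepsilon,t}<\delta/2\qquad\text{for $|t|\le K$ and all small $\varepsilon$.}
\]
Cover the support of $f(1-\theta_i)$ by finitely many compact intervals in $\cG\setminus\cE$. Apply Proposition \ref{prop:tilt} to each, with $N>4/\alpha$, and put $r=2\varepsilon^N$. If one of the resulting intervals of length $\varepsilon^N$ has mass at least $2r^\alpha$, then the integrand of $B_r$ vanishes on it, by \eqref{eq:M}. The remaining ones have total mass at most $C\varepsilon^{-4}r^\alpha$. Hence, for $|t|\le K$ and small $\varepsilon$,
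\[
B_r(n_\varepsilon,t)\le\delta/2+C\varepsilon^{2N}+C\varepsilon^{N\alpha-4}<\delta .
\]

\medskip\noindent{\it Conclusion.}
Let $\varphi$ range over a countable subset of $C_c^\infty$ that is dense in $L^2(\R^d)$. Let $f$ range over a countable family for which the sets $\{f=1\}$ cover $\cG$. Let $\alpha,\delta$ range over the rationals in $(0,1)$, and $K$ over the positive integers. Intersect all the sets $\mathcal U_A$ and $\mathcal U_B$, and remove the rational directions. By Baire's theorem the result is a dense $G_\delta$ set $\mathcal D$.

Take $n\in\mathcal D$ and any $t$. For each $\varphi,f,\alpha$ there is a sequence $r\to0$ along which $A_r\to0$, and another along which $B_r\to0$. Along subsequences the integrands tend to zero $\mu$-almost everywhere. Using \eqref{eq:M} and letting $\alpha\to0$, we obtain, for $\mu$-almost every $E\in\cG$,
\[
\liminf_{r\to0}\frac{\log\mu([E-r,E+r])}{\log r}=0,\qquad
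\limsup_{r\to0}\frac{\log\mu([E-r,E+r])}{\log r}\ge1 .
\]
We now use two standard facts \cite[Proposition 2.3]{Fa}. The set on which the first relation holds has Hausdorff dimension zero. A Borel set of positive $\mu$-measure on which the second holds has packing dimension at least one. Since the vectors $\varphi$ form a countable dense set, assertions (2) and (3) follow.

Assertion (2) excludes absolutely continuous spectrum in $\cG$, and (3) excludes eigenvalues. Finally, $\cG\subset\sigma(H_{n,t})$ by Lemma \ref{lem:fill}. \qed

\section{Tilted surfaces; proof of Proposition \ref{prop:tilt}}\label{sec:tilt}

We reduce the equation for an approximate eigenfunction to one scalar transport equation for each iso-energy sheet. Constants in this section are uniform in $E\in I$, $|t|\le K$ and small $\varepsilon$.

\subsection{Flattening the surface}

Let $t_\varepsilon=t\sqrt{1+\varepsilon^2}$ and $X=t_\varepsilon+\varepsilon\omega\cdot y$. The crystal occupies $\{s>X\}$. The shear $s\mapsto s-X$ preserves volume and turns $H_{n_\varepsilon,t}$ into
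\[
L=(D_y-\varepsilon\omega D_s)^2+D_s^2+{\bf 1}_{\{s>0\}}V(y,s+X).
\]
We keep the name $\varphi$ for the sheared vector. Its support is bounded in $y$, so all $k$-derivatives of $\widetilde\varphi(k)$ are uniformly bounded in $\fh$. Note also that
\begin{equation}\label{eq:shift}
(e^{i\sigma X}\psi)^\sim(k)=e^{i\sigma t_\varepsilon}\,\widetilde\psi(k-\varepsilon\sigma\omega).
\end{equation}

\subsection{Two exact identities}

A {\it symbol} is a smooth function $p(k,\tau)$ with values in the dual space $\fd^*$, compactly supported in $\tau$, such that $p(k+b,\tau)=p(k,\tau)e^{ib\cdot y}$ for $b\in\Gamma^*$. Writing $p(k,\tau)=\int\widehat p(k,\sigma)e^{i\sigma\tau}d\sigma$, we define a scalar function on $\T$ by
\[
\big(\Op(p)\psi\big)(k)=\int\widehat p(k,\sigma)\,(e^{i\sigma X}\psi)^\sim(k)\,d\sigma .
\]
Here $\widehat p$ decays rapidly in $\sigma$, and $\|e^{i\sigma X}\psi\|_{H^2}\le C(1+|\sigma|)^2\|\psi\|_{H^2}$. Therefore
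\[
\|\Op(p)\psi\|_{L^2(\T)}\le C\|\psi\|_{H^2}.
\]
If $p$ is smooth with values in $\fh^*$, then $\|\psi\|_{H^2}$ may be replaced by $\|\psi\|_{L^2}$.

\begin{lemma}\label{lem:id}
For every symbol $p$,
\begin{equation}\label{eq:left}
(t_\varepsilon+i\varepsilon\omega\cdot\nabla_k)\Op(p)=\Op(\tau p+i\varepsilon\omega\cdot\nabla_kp).
\end{equation}
If $p$ is smooth with values in $\fh^*$, then on the domain of $L$
\begin{equation}\label{eq:right}
\Op(p)(L-E)=\Op\big(p\,(h-E)+\varepsilon p_1+\varepsilon^2p_2\big),
\end{equation}
where
\[
p_1=-2(pD_s-i\partial_\tau p)\,\omega\cdot(D_y+k),\qquad
p_2=pD_s^2-2i(\partial_\tau p)D_s-\partial_\tau^2p .
\]
\end{lemma}

\begin{proof}
By \eqref{eq:shift}, the operator $t_\varepsilon+i\varepsilon\omega\cdot\nabla_k$ acts on $(e^{i\sigma X}\psi)^\sim$ as $-i\partial_\sigma$, in the sense of distributions. Integration by parts in $\sigma$ gives \eqref{eq:left}.

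For \eqref{eq:right}, expand the periodic function $\tau\mapsto{\bf 1}_{\{s>0\}}V(y,s+\tau)$ as $\sum_lV_l(y,s)e^{2\pi il\tau/|m|}$. The potential in $L$ is then $\sum_lV_le^{2\pi ilX/|m|}$. Each $V_l$ acts fiberwise and commutes with $X$. So the potential simply multiplies the symbol by ${\bf 1}_{\{s>0\}}V(y,s+\tau)$.

Moving $e^{i\sigma X}$ to the right of the kinetic term turns that term into
\[
\big(D_y+k-\varepsilon\omega(D_s+\sigma)\big)^2+D_s^2 .
\]
Expand the square. Multiplication of $\widehat p$ by $\sigma$ corresponds to applying $-i\partial_\tau$ to $p$, and \eqref{eq:right} follows.
\end{proof}

\subsection{Reduction to scalar amplitudes}

Put $\eta=\varepsilon^{4N}$. Let $E\in I$, and let $\psi$ be any vector in the domain of $L$ with
\begin{equation}\label{eq:quasi}
\|\psi\|=1,\qquad\|(L-E)\psi\|\le\eta .
\end{equation}
Elliptic regularity gives $\|\psi\|_{H^2}\le C$.

Choose $\delta_0>0$ so that the {\it collars} $\{|\tau-T_j(k,E)|<\delta_0\}$ of the sheets in Lemma \ref{lem:sheets} are disjoint. Fix $\chi\in C_c^\infty(-\delta_0,\delta_0)$ with $\chi(0)=1$, and set
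\[
a_j(k,\tau)=\chi(\tau-T_j(k,E))\,e_j(k,E)^*,\qquad c_j=\Op(a_j)\psi .
\]
Then $\|c_j\|_{L^2(\T)}\le C$. The next lemma says that the amplitudes $c_j$ determine $\psi$ to all orders in $\varepsilon$.

\begin{lemma}\label{lem:div}
Let $J$ be a finite set of indices. Let $q$ be a symbol, smooth in $E\in I$, that vanishes in the collars with $j\notin J$. Then
\[
\Op(q)\psi=\sum_{j\in J}\beta_j(k,E;\varepsilon)\,c_j+O_{L^2(\T)}(\eta).
\]
Each $\beta_j$ is a polynomial in $\varepsilon$ whose coefficients are smooth on $\T\times I$, linear in $q$, and independent of $\psi$ and $t$. Its constant term is $q(k,T_j)e_j$. The bounds are uniform when $q$ ranges over a set with a common support in $\tau$ and uniformly bounded derivatives.
\end{lemma}

\begin{proof}
Let $\beta_j^0=q(k,T_j)e_j$, a periodic scalar function, and let $q^\circ=q-\sum_{j\in J}\beta_j^0a_j$. On every sheet, $q^\circ$ annihilates $\ker(h-E)$. We claim that
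\[
p=q^\circ(h-E)^{-1}
\]
extends smoothly across the sheets, with values in $\fh^*$.

Near the $j$-th sheet, $(h-E)^{-1}$ is the sum of $(\lambda-E)^{-1}\Pi$ and a smooth family of operators from $\fh$ to $\fd$. Here $\Pi(k,\tau)$ is the eigenprojection of $\lambda(k,\tau)$. The smooth function $q^\circ\Pi$ vanishes at $\tau=T_j$, where $\lambda-E$ has a simple zero by Lemma \ref{lem:sheets}(1). The quotient is therefore smooth, as claimed.

Since $q=\sum_{j\in J}\beta^0_ja_j+p(h-E)$, identity \eqref{eq:right} gives
\[
\Op(q)\psi=\sum_{j\in J}\beta_j^0c_j+\Op(p)(L-E)\psi-\varepsilon\Op(p_1+\varepsilon p_2)\psi .
\]
The middle term is $O(\eta)$ by \eqref{eq:quasi}. The symbols $p_1$ and $p_2$ again vanish in the collars with $j\notin J$, so the same step applies to the last term. After $4N$ steps the remainder is $O(\varepsilon^{4N}\|\psi\|_{H^2})=O(\eta)$.
\end{proof}

We apply the lemma twice. First, \eqref{eq:left} gives
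\[
(t_\varepsilon+i\varepsilon\omega\cdot\nabla_k-T_j)c_j=\Op\big((\tau-T_j)a_j\big)\psi+i\varepsilon\Op(\omega\cdot\nabla_ka_j)\psi .
\]
Both symbols on the right are supported in the $j$-th collar, and the first vanishes on the sheet. Lemma \ref{lem:div} with $J=\{j\}$ yields the {\it transport equation}
\begin{equation}\label{eq:transport}
(t_\varepsilon+i\varepsilon\omega\cdot\nabla_k-F_j)\,c_j=O_{L^2(\T)}(\eta).
\end{equation}
Here $F_j(k,E;\varepsilon)$ is independent of $\psi$, and $F_j=T_j+O(\varepsilon)$ in $C^\infty(\T\times I)$.

Second, choose a real $\theta\in C_c^\infty(\R)$ equal to $1$ on $[-2K-1,2K+1]$. For small $\varepsilon$ we have $\theta(X)\varphi=\varphi$. With $q=\theta(\tau)\widetilde\varphi(k)^*$ it follows that $\langle\varphi,\psi\rangle=\int_\T\Op(q)\psi\,dk$. Let $J$ be the finite set of indices whose collars meet $\supp\theta$ for some $(k,E)$. Then
\begin{equation}\label{eq:pair}
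\langle\varphi,\psi\rangle=\sum_{j\in J}\int_\T\beta_jc_j\,dk+O(\eta),
\end{equation}
and all $k$-derivatives of these $\beta_j$ are uniformly bounded.

\subsection{Solution of the transport equation}

Let $\Lambda_j(E;\varepsilon)=\int_\T F_j\,dk$. By \eqref{eq:dio}, the equation
\[
\omega\cdot\nabla_kg_j=F_j-\Lambda_j
\]
has a solution of mean zero that is bounded in $C^\infty(\T)$. Since $T_j$ is real, $\operatorname{Im}g_j=O(\varepsilon)$. Thus $|e^{ig_j/\varepsilon}|$ is bounded above and below. Write
\[
c_j=e^{-ig_j/\varepsilon}\sum_{\gamma\in\Gamma}c_{j,\gamma}e^{-ik\cdot\gamma}.
\]
Then $\sum_\gamma|c_{j,\gamma}|^2\le C$, and \eqref{eq:transport} becomes
\begin{equation}\label{eq:modes}
\sum_\gamma|t_\varepsilon+\varepsilon\omega\cdot\gamma-\Lambda_j|^2\,|c_{j,\gamma}|^2\le C\eta^2 .
\end{equation}

Call $E\in I$ {\it resonant} if
\[
|t_\varepsilon+\varepsilon\omega\cdot\gamma-\operatorname{Re}\Lambda_j(E;\varepsilon)|\le\varepsilon^N
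\quad\text{for some $j\in J$ and $|\gamma|\le\varepsilon^{-2}$.}
\]
There are at most $C\varepsilon^{-4}$ pairs $(j,\gamma)$. By Lemma \ref{lem:sheets}(1), $\partial_E\operatorname{Re}\Lambda_j$ has a positive lower bound for small $\varepsilon$. Hence the resonant energies lie in a union $\cR$ of at most $C\varepsilon^{-4}$ intervals of length $\varepsilon^N$.

Suppose that $E\in I\setminus\cR$. By \eqref{eq:modes}, the modes with $|\gamma|\le\varepsilon^{-2}$ contribute $O(\eta\varepsilon^{-N})$ to \eqref{eq:pair}. The function $\beta_je^{-ig_j/\varepsilon}$ has $H^{4N}(\T)$ norm $O(\varepsilon^{-4N})$. Its Fourier coefficients with $|\gamma|>\varepsilon^{-2}$ therefore have $\ell^2$ norm $O(\varepsilon^{4N})$, and the remaining modes contribute $O(\eta)$. Consequently
\[
|\langle\varphi,\psi\rangle|\le C\varepsilon^{3N}\qquad\text{for every $\psi$ satisfying \eqref{eq:quasi}.}
\]
If ${\bf 1}_{[E-\eta,E+\eta]}(L)\varphi\ne0$, take $\psi$ to be its normalization. In all cases we obtain
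\[
\mu_{n_\varepsilon,t}([E-\eta,E+\eta])\le C\varepsilon^{6N},\qquad E\in I\setminus\cR .
\]
The set $I\setminus\cR$ is covered by $C\varepsilon^{-4N}$ intervals of this form. This proves Proposition \ref{prop:tilt}. \qed

\section{Generic potentials; proof of Proposition \ref{prop:gen}}\label{sec:gen}

We must show that periodic perturbations move the entries of the Schur complement independently. There are two difficulties. Products of solutions can satisfy linear relations, as plane waves do. Also, a periodic $W$ in \eqref{eq:dS} sees only the sum of such a product over all layers of the crystal. Lemmas \ref{lem:quad} and \ref{lem:per} deal with these in turn.

\subsection{Transversality}

\begin{lemma}\label{lem:trans}
Let $U\subset\cV\times\R^a$ be open and let $\Phi:U\to\R^{a'}$ be smooth, where $a'\ge a$. Assume that $\partial_V\Phi$ is everywhere onto. Then for $V$ outside a negligible set, $\Phi(V,\cdot)$ has at most countably many zeros, and none if $a'>a$.
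\end{lemma}

\begin{proof}
Trigonometric polynomials are dense in $\cV$. We can thus cover $U$ by countably many sets $C\times C'\subset U$, with $C$ closed and $C'$ compact, on each of which $\partial_V\Phi$ is already onto when restricted to the polynomials of some fixed degree.

Consider the $V\in C$ for which $\Phi(V,\cdot)$ has a zero in $C'$ where its derivative is not onto. They form a closed set. By Sard's theorem, in its parametric form, this set is null in each translate of that space of polynomials. Hence it is thin. Finally, a zero at which the derivative is onto is isolated if $a'=a$, and cannot exist if $a'>a$.
\end{proof}

\subsection{Quadratic relations among solutions}

\begin{lemma}\label{lem:quad}
There is a negligible set $\mathcal N_0$ such that the following holds for $V\notin\mathcal N_0$. Let $E\in\R$, and let $u_1,\dots,u_r$, $r\le4$, be linearly independent real solutions of $(-\Delta+V)u=Eu$ on a connected open set. Then $Q(u_1,\dots,u_r)\not\equiv0$ for every non-zero real quadratic form $Q$.
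\end{lemma}

\begin{proof}
All solutions are real-analytic. Suppose that $Q(u)\equiv0$. By linear independence, $Q$ is indefinite. After a linear change of the $u_i$ the relation reads
\[
u_1u_2=Q'(u_3,\dots,u_r),
\]
and $Q'\ne0$ by analyticity.

Work on a ball where $u_1\ne0$, and put $\rho=\log u_1^2$ and $\xi_i=u_i/u_1$. The operator $\Delta+\nabla\rho\cdot\nabla$ annihilates each $\xi_i$. Applying it to $\xi_2=Q'(\xi_3,\dots,\xi_r)$ gives
\[
\sum_{i,j\ge3}Q'_{ij}\,\nabla\xi_i\cdot\nabla\xi_j=0 .
\]
If $Q'$ were semidefinite, a non-trivial combination of $\xi_3,\dots,\xi_r$ would be constant, contrary to independence. So $r=4$, and after another linear change $Q'=u_3u_4$. The non-constant functions $\xi=\xi_3$ and $\zeta=\xi_4$ then satisfy
\begin{equation}\label{eq:sys}
\Delta\xi+\nabla\rho\cdot\nabla\xi=0,\qquad
\Delta\zeta+\nabla\rho\cdot\nabla\zeta=0,\qquad
\nabla\xi\cdot\nabla\zeta=0,
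\end{equation}
while
\begin{equation}\label{eq:Vrho}
V=E+\tfrac12\Delta\rho+\tfrac14|\nabla\rho|^2 .
\end{equation}

We show that this confines a jet of $V$ to a set of high codimension. Choose a point $x_0$, and orthonormal coordinates from a fixed countable dense family, with $\partial_1\xi\,\partial_1\zeta\ne0$ at $x_0$. Apply $\partial_1$ to the third equation in \eqref{eq:sys}. The three equations are now linear in $(\partial_1^2\xi,\partial_1^2\zeta,\partial_1\rho)$, with matrix
\[
\begin{pmatrix}1&0&\partial_1\xi\\0&1&\partial_1\zeta\\ \partial_1\zeta&\partial_1\xi&0\end{pmatrix},
\qquad\det=-2\,\partial_1\xi\,\partial_1\zeta\ne0 .
\]
They express these three derivatives as rational functions of the first derivatives of $\rho$ in $x'=(x_2,\dots,x_d)$, and of the derivatives of $\xi,\zeta$ of order at most two that contain $\partial_1$ at most once.

Differentiate repeatedly and use induction on the number of $x_1$-derivatives, as in the Cauchy--Kovalevskaya theorem. The $(l+2)$-jet of $\rho$ at $x_0$ is then a universal rational function of the $x'$-derivatives, of order at most $l+3$, of the five functions $\xi,\partial_1\xi,\zeta,\partial_1\zeta,\rho$. By \eqref{eq:Vrho}, the $l$-jet of $V$ at $x_0$ equals $\Psi_l(w)$, where $\Psi_l$ is a universal smooth map and $w$ lies in an open set of dimension at most $1+5(l+4)^{d-1}$.

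The space of $l$-jets has dimension $\binom{l+d}{d}$. Fix $l$ so large that this exceeds $d+1+5(l+4)^{d-1}$. Every jet at $x_0$ is the jet of a trigonometric polynomial. Lemma \ref{lem:trans} therefore applies to
\[
\Phi(V,x_0,w)=\operatorname{jet}^l_{x_0}V-\Psi_l(w),
\]
and shows that $V$ lies in a negligible set. Let $\mathcal N_0$ be the union of these sets over the countable family of coordinates.
\end{proof}

\subsection{Separating the layers}

\begin{lemma}\label{lem:per}
Let $u_1,\dots,u_r$ be surface states with the same $\tau$ and $E$. Let $G$ be a linear combination of products $\overline{u_i}u_j$ in which both factors have the same quasi-momentum. If
\[
\int_{(\R^\nu/\Gamma)\times(\tau,\infty)}WG=0\qquad\text{for all }W\in\cV,
\]
then $G\equiv0$ in $\{s>\tau\}$.
\end{lemma}

\begin{proof}
Let $m_0$ generate $\Z^d/\Gamma\cong\Z$, with $m_0\cdot n_0>0$. The hypothesis says that the $\Z^d$-periodization of ${\bf 1}_{\{s>\tau\}}G$ has no non-zero Fourier coefficient, so it vanishes. On a small ball centered at a point of $\{s=\tau\}$ this reads
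\[
{\bf 1}_{\{s>\tau\}}G(x)=-\sum_{l\ge1}G(x+lm_0).
\]
The translated balls stay a fixed distance inside the crystal. By interior analytic regularity, $u_i(\cdot+lm_0)$ and $\overline{u_i}(\cdot+lm_0)$ extend holomorphically to a fixed complex neighborhood of the ball. There they are bounded by a constant times their local $L^2$ norms, and these norms are square-summable in $l$. The right side is therefore real-analytic in the ball. It vanishes where $s<\tau$, and hence throughout the ball. So $G$ vanishes on an open set, and by analyticity in the whole half-space.
\end{proof}

\subsection{Counting conditions}\label{sec:count}

There are countably many rational directions, so we may fix $n_0$. We consider three kinds of points, always with $V\notin\mathcal N_0$ and $E\in\cG$. Near each point we define a map $\Phi$ from entries of the Schur complements of Section \ref{sec:schur}.

\medskip\noindent{\it (a) A multiple eigenvalue, with $2k\notin\Gamma^*$.}
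Take
\[
\Phi=(S_{11},S_{22},\operatorname{Re}S_{12},\operatorname{Im}S_{12}).
\]
The variables other than $V$ are $(k,\tau,E)$, so $a=\nu+2\le4=a'$. The states $u_1,u_2$ and their conjugates have different Floquet multipliers. Hence the real and imaginary parts of $u_1,u_2$ are four linearly independent real solutions.

\medskip\noindent{\it (b) A multiple eigenvalue, at a fixed $k$ with $2k\in\Gamma^*$.}
The space of surface states is invariant under conjugation, so we choose a real basis. Take $\Phi=(S_{11},S_{22},\operatorname{Re}S_{12})$. The other variables are $(\tau,E)$, so $a=2<3=a'$.

\medskip\noindent{\it (c) A common eigenvalue at $k=0$, $k=b/2$ and $k=b/4$,} where $b$ is a fixed primitive vector of $\Gamma^*$.
Let $\Phi$ consist of the $(1,1)$ entries of the three Schur complements, with the first two surface states chosen real. Again $a=2<3=a'$. The quasi-momenta $0,b/2,\pm b/4$ are distinct modulo $\Gamma^*$. So the first two states and the real and imaginary parts of the third are linearly independent.

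\medskip
In each case $\partial_V\Phi$ is onto at the given point, and hence nearby. Otherwise, by \eqref{eq:dS} and Lemma \ref{lem:per}, a non-zero quadratic form would vanish on at most four independent real solutions. Lemma \ref{lem:quad} forbids this.

Sort the points of each kind by the multiplicities of the eigenvalues involved. Near a given point, every point of the same class is a zero of $\Phi$, by Section \ref{sec:schur}. Since $\cV$ is separable, countably many of these neighborhoods cover each class. We apply Lemma \ref{lem:trans} in each of them. For $V$ outside a negligible set, there are then at most countably many points of kind (a), and none of kinds (b) and (c). The statements about (a) and (b) give Proposition \ref{prop:gen}(1). The statement about (c) gives Proposition \ref{prop:gen}(2). \qed

\appendix

\section{Filling of the gaps}\label{app:fill}

For a planar Dirichlet cut the following lemma is due to Gontier \cite{Go}. We give a proof that covers all our cases.

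\begin{lemma}\label{lem:fill}
If $n$ is not rational, then $\cG\subset\sigma(H_{n,t})$ for every $t$.
\end{lemma}

\begin{proof}
Translation by $tn$ fixes the surface and replaces $V$ by $V(\cdot+tn)$, which is continuous in $t$ in the supremum norm. Also, $H_{n,t}$ and $H_{n,t+m\cdot n}$ are unitarily equivalent for $m\in\Z^d$, and $\Z^d\cdot n$ is dense in $\R$. So $\sigma(H_{n,t})$ does not depend on $t$. Suppose that it omits some $E\in\cG$.

Fix $c>\|V\|_\infty$ and put $a=E+c$. Let $B_t=(H_{n,t}+c)^{-1}$, extended by zero to $L^2(\R^d)$ in case (D). Comparison of quadratic forms shows that $B_t$ is non-increasing in $t$. It is norm continuous, by the translation above and because it maps $L^2$ boundedly into $H^1(\R^d)$. By assumption, $1-aB_t$ has a uniformly bounded inverse.

Let $R_t=B_t(1-aB_t)^{-1}$, and let $t<t'$ be close. Along the segment from $B_t$ to $B_{t'}$, the derivative of $B(1-aB)^{-1}$ is
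\[
(1-aB)^{-1}(B_{t'}-B_t)(1-aB)^{-1}\le0 .
\]
Thus $R_t$ is non-increasing on $\R$. As $t\to-\infty$ it converges strongly to $(\Hb-E)^{-1}$. As $t\to+\infty$ it converges strongly to $0$ in case (D), and to $(-\Delta-E)^{-1}\ge0$ in case (F). Hence $(\Hb-E)^{-1}\ge0$, which contradicts $E>\inf\sigma(\Hb)$.
\end{proof}

\end{document}
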